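\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\cc}{\mathbf c}
\newcommand{\vv}{\mathbf v}
\newcommand{\St}{\mathsf S}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}
\allowdisplaybreaks

\title[Yamabe compactness outside infinite codimension]{Compactness for the Yamabe equation outside a set of metrics of infinite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
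\begin{abstract}
Schoen's compactness conjecture for the Yamabe equation fails in dimensions $n\ge25$. We prove that it fails only on a set of smooth metrics of infinite codimension: in a generic family depending on any finite number of parameters, every member has a compact set of solutions.

The reason is local. A point $p$ near which $|W|+|\nabla W|\ge c\,d(\cdot,p)^N$ for some $N$ is never a blow-up point, however high the order to which the Weyl tensor vanishes at $p$. We also show that, for every smooth metric not conformal to the round sphere, blow-up is faster than every power of the distance to the blow-up point. No bound on the volume or the Morse index is assumed.

The proof combines a reflection principle, which determines the direction of the force on an extremal bubble, with a selection principle based on a derivation of a field of asymptotic numbers.
\end{abstract}
\maketitle
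\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$, with scalar curvature $R_g$ and Weyl tensor $W_g$. The conformal metric $u^{4/(n-2)}g$ has scalar curvature $4n(n-1)$ exactly when
\begin{equation}\label{eq:yamabe}
-L_gu=n(n-2)u^{\frac{n+2}{n-2}},\qquad L_g:=\Delta_g-\frac{n-2}{4(n-1)}R_g .
\end{equation}
By a solution we always mean a smooth positive solution. Solutions exist if and only if the Yamabe constant is positive, by the work of Yamabe, Trudinger, Aubin, and Schoen; see \cite{LeeParker}. We call $p$ a \emph{blow-up point} if $u_j(p_j)\to\infty$ for some solutions $u_j$ and points $p_j\to p$.

Schoen conjectured that the solutions form a compact set unless $(M,g)$ is conformal to the round sphere, and proved this for locally conformally flat metrics \cite{Schoen}. After work of Li--Zhu \cite{LiZhu}, Druet \cite{Druet}, Marques \cite{MarquesApriori}, and Li--Zhang \cite{LiZhang2,LiZhang3} in low dimensions, Khuri--Marques--Schoen \cite{KMS} proved the conjecture for $n\le24$, given the positive mass theorem. That theorem, due to Schoen--Yau \cite{SchoenYau} in low dimensions, has now been proved in all dimensions; see Brendle--Wang \cite{BrendleWang} and the references there. For $n\ge25$, Brendle \cite{Brendle} and Brendle--Marques \cite{BrendleMarques} found smooth counterexamples. Gong--Li \cite{GongLi} showed that even the volumes of the solutions may be unbounded.

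\subsection{Main results and sharpness}
Set
\[
\WW_g:=|W_g|+|\nabla_gW_g| .
\]
In high dimensions the basic positive result is due to Li--Zhang \cite{LiZhang2}: compactness holds if $\WW_g$ has no zero. Marques \cite{MarquesBlowup} constructed blow-up points where $W_g$ vanishes only to finite order, and Gong--Li--Matos \cite{GLM} determined the lowest possible order. For $n\ge52$, their examples have $\nabla^2W_g\ne0$ everywhere. In these dimensions, therefore, no weaker bound on the vanishing order implies compactness.

The metrics excluded by the Li--Zhang criterion form a set of finite codimension, so they cannot be avoided in families with many parameters. This leaves open how exceptional the counterexamples are.

\medskip
\noindent{\bf Question.} {\it Is there a compactness criterion that allows the Weyl tensor to vanish to arbitrarily high order? Can noncompactness be removed from every finite-parameter family of metrics by a small perturbation?}
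\medskip

We answer both parts affirmatively. Say that $g$ is of \emph{finite type at $p$} if there are $c>0$ and $N\ge1$ such that
\begin{equation}\label{eq:finite-type}
\WW_g(x)\ge c\,d(x,p)^N\qquad\text{for all $x$ near $p$.}
\end{equation}
If \eqref{eq:finite-type} holds for $g$, it holds for every metric with the same $(N+3)$-jet at $p$.

\begin{theorem}\label{thm:finite-type}
Let $(M,g)$ be a closed connected smooth manifold of dimension $n\ge4$. If $g$ is of finite type at $p$, then $p$ is not a blow-up point. If $g$ is of finite type at every point, the set of solutions of \eqref{eq:yamabe} is compact in $C^\infty(M)$.
\end{theorem}

By the examples of \cite{GLM}, the theorem becomes false for $n\ge52$ if $|\nabla^2W_g|$ is added to $\WW_g$. In those examples $\WW_g$ vanishes to infinite order along a line through $p$. Theorem~\ref{thm:finite-type} shows that every counterexample has a degeneracy of this kind: $\WW_g$ vanishes to infinite order along some sequence of points tending to each blow-up point. This imposes infinitely many conditions on the metric.

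\begin{theorem}\label{thm:codimension}
Let $M$ be a closed connected manifold of dimension $n\ge4$, and let $\mathcal X$ be a compact manifold of any dimension, possibly with boundary. The space of smooth families $(g_y)_{y\in\mathcal X}$ of metrics on $M$ contains a $C^\infty$-open and dense subset on which every $g_y$ is of finite type at every point. For such a family, the solution set of \eqref{eq:yamabe} is compact for every $y\in\mathcal X$.
\end{theorem}

The mechanism behind Theorem~\ref{thm:finite-type} also gives an estimate with no hypothesis on the Weyl tensor.

\begin{theorem}\label{thm:rate}
Let $(M,g)$ be a closed connected smooth manifold of dimension $n\ge3$, not conformal to the round sphere. Given $p\in M$ and $r,\alpha>0$, there is $C$ such that every solution satisfies
\[
u\le C\,\mathsf M^{\alpha}\quad\text{on }B_{r\mathsf M^{-\alpha}}(p),\qquad\text{where }\mathsf M:=1+\sup_{B_r(p)}u .
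\]
In particular, if $\max_Mu_j=u_j(p_j)\to\infty$ and $p_j\to p$, then $d(p_j,p)^Nu_j(p_j)\to\infty$ for every $N$.
\end{theorem}

In \cite{Brendle,BrendleMarques,GLM}, the $j$th bubble lies at distance $1/j$ from $p$ and has an exponentially small scale. Theorem~\ref{thm:rate} shows that no polynomial relation between these two lengths is possible.

For $n\le24$, Theorems~\ref{thm:finite-type} and \ref{thm:rate} follow from \cite{KMS}. Except in the proof of Theorem~\ref{thm:codimension}, we therefore assume that $n\ge25$ and that the Yamabe constant is positive. In this range we use the positive mass theorem only at points where $\nabla^lW_g=0$ for all $l\le(n-6)/2$.

\subsection{Proof strategy}
We cannot assume that blow-up is isolated and simple, or that the number of bubbles is bounded. Instead, we find one bubble that cannot be in equilibrium.

\par\medskip\noindent\textbf{The reduced functional.}
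A single bubble with center and scale $z=(\xi,\varepsilon)$ has a volume deficit $E(z)>0$. Suppose that $|\xi|$, the distance to $p$, is bounded by a positive power of $\varepsilon$. Taylor's theorem then makes $E$ a polynomial in $\xi,\varepsilon,\log\varepsilon$, up to a negligible error. Such a function increases along any algebraic arc leaving $(p,0)$.

\par\medskip\noindent\textbf{The force on an extremal bubble.}
The bubbles of a solution form a subset of hyperbolic $(n+1)$-space. Suppose that all the others lie on one side of a hyperplane through $z$. We show that they pull $z$ toward that side, so that $\nabla E(z)$ cannot point to it. This is needed with an angular accuracy close to $\varepsilon$. We obtain it by reflection in spheres, without expanding the interactions.

\par\medskip\noindent\textbf{Choosing the bubble.}
With boundedly many bubbles one could apply the curve selection lemma to the whole configuration. In general we replace differentiation along an arc by a derivation $\partial$ acting on sequences of real numbers. It assigns a velocity $\partial z$ to each bubble, and $E$ increases in that direction. We prove that some bubble is extremal with respect to its own velocity, which contradicts the preceding step.

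\par\medskip\noindent\textbf{Related results and methods.}
The lower bound for $E$ is a variant of Brendle's test function estimate \cite{BrendleFlow}. Reflection arguments for singular or concentrating solutions go back to Caffarelli--Gidas--Spruck \cite{CGS}, Schoen \cite{Schoen}, and Chen--Lin \cite{ChenLin}, and were used on curved backgrounds by Li--Zhang \cite{LiZhang2}. The divergence identity in Lemma~\ref{lem:flat} is of Obata's type \cite{Obata}, and \eqref{eq:3G} is a form of the $3G$ inequality \cite{CFZ}. The iteration in Lemma~\ref{lem:selection} is modeled on the variational principle of Borwein--Preiss \cite{BorweinPreiss}. Theorem~\ref{thm:codimension} is deduced from Theorem~\ref{thm:finite-type} by Tougeron's codimension argument \cite{Tougeron} and a transversality computation from \cite{GLM}.

Sections~\ref{sec:bubbles} and \ref{sec:reduced} construct and estimate $E$. Sections~\ref{sec:reflection} and \ref{sec:force} determine the direction of the force. Section~\ref{sec:selection} selects the bubble and proves the theorems. Appendices~\ref{app:chart} and \ref{app:expansion} contain two computations with the Green function.

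\subsection{Notation}
Put $m:=\frac{n-2}2$, $q:=\frac{n+2}{n-2}$, and $n':=\frac n{n-1}$. Bubble parameters are written $z=(\xi,\varepsilon)$ and $z'=(\zeta,\delta)$, and $\Lambda:=|\log\varepsilon|$. Gradients in $z$ refer to the product metric on $M\times(0,\infty)$ and an orthonormal frame. For $z$ in the hyperbolic space $\HH:=\R^n\times(0,\infty)$, set
\[
U^0_z(x):=\varepsilon^m(\varepsilon^2+|x-\xi|^2)^{-m},\qquad \mathsf v:=\int_{\R^n}(U^0_z)^{q+1}dx .
\]
By \cite{CGS}, these are the only positive solutions of $-\Delta u=n(n-2)u^q$ on $\R^n$. We write $f^\pm:=\max(\pm f,0)$, and $f\asymp h$ if $C^{-1}h\le f\le Ch$. The letter $c_n$ denotes positive dimensional constants. The index of a sequence is usually suppressed.

\section{Bubbles and the projected family}\label{sec:bubbles}

\subsection{The round sphere}
Let $\sigma$ be the uniform probability measure on $S^n\subset\R^{n+1}$, and let $e:=(0,\dots,0,1)$. Define
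\[
\TT_0\mu(\theta):=\gamma_0\int|\theta-\theta'|^{2-n}d\mu(\theta'),
\]
with $\gamma_0$ chosen so that $\TT_0\sigma=1$. We identify a function $F$ with the measure $F\sigma$. The eigenspace of $\TT_0$ for the eigenvalue $1/q$ consists of the linear functions. For every $\theta_0\in S^n$,
\begin{equation}\label{eq:log}
\TT_0\bigl[\varepsilon^2(\varepsilon+|\cdot-\theta_0|)^{-2}\bigr]\le C\varepsilon^2\Lambda .
\end{equation}
The map
\[
k(\zeta,\delta):=\frac{(2\zeta,\ |\zeta|^2+\delta^2-1)}{|\zeta|^2+\delta^2+1}
\]
identifies $\HH$ with the Klein ball. For $\delta=0$ it is the inverse stereographic projection, which carries $U^0_{z'}/U^0_{(0,1)}$ to $\beta_{k(z')}$, where
\[
\beta_k(\theta):=(1-|k|^2)^{m/2}(1-k\cdot\theta)^{-m}.
\]
We locate bubbles by the conformally covariant transform
\[
\PP F(k):=\int F\beta_k^q\,d\sigma,\qquad\text{so that}\qquad\PP(\TT_0\mu)(k)=\int\beta_k\,d\mu .
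\]
Since $\int\beta_k^{q+1}d\sigma=1$, strict concavity of $x\mapsto x^{q/(q+1)}$ shows that $\PP1$ has a unique, nondegenerate maximum at $0$. Fix $\eta_0\in(0,\frac1{10})$ and a ball about $0$ with two properties. If $\|F-1\|_{L^1}\le2\eta_0$, then $\PP F$ has uniformly negative definite Hessian on the ball. If $\|\beta_k-1\|_{L^1}\le2\eta_0$, then $k$ lies in the ball.

\subsection{Comparison with the sphere}
Let $G$ be the Green function of $-L_g$, normalized so that $G\sim d^{2-n}$. Hadamard's construction \cite[\S17.4]{Hormander} gives, near the diagonal,
\begin{equation}\label{eq:hadamard}
G=G_0\,d^{2-n}+G_1\log d+G_2,\qquad G_0=1+O(d^2),
\end{equation}
with $G_0,G_1,G_2$ smooth. In particular $\Gamma:=G^{-1/m}$ belongs to $C^4(M\times M)$. Put
\[
\varrho:=\varepsilon^2+\Gamma(\xi,\cdot),\quad U_z:=(\varepsilon/\varrho)^m,\quad d\nu_z:=\mathsf v^{-1}U_z^{q+1}dV_g,\quad Y:=\varepsilon\nabla_z\log U_z,
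\]
\[
\TT_z\phi(x):=\gamma_0\int_M\Bigl(\frac{4\varepsilon^2\Gamma(x,y)}{\varrho(x)\varrho(y)}\Bigr)^{-m}\phi(y)\,d\nu_z(y).
\]
Then $-L_g(U_z\TT_z\phi)=n(n-2)U_z^q\phi$. Thus \eqref{eq:yamabe} reads $u/U_z=\TT_z(u/U_z)^q$. Norms $\|\cdot\|_r$ on $M$ refer to $\nu_z$.

Define
\[
X(x):=-\tfrac12\nabla_\xi\log\Gamma(\xi,x),\qquad \hat x:=X(x)/|X(x)|^2\in T_\xi M\cup\{\infty\},\qquad\hat\xi:=0 .
\]
For a fixed small $r_0$, set
\[
M_\xi:=\{|\hat x|<r_0\},\qquad\Theta(x):=k(\hat x/\varepsilon,0),\qquad k_z(z'):=k(\hat\zeta/\varepsilon,\delta/\varepsilon).
\]
All scales are henceforth at most a sufficiently small constant $\varepsilon_0$.

\begin{lemma}[The spherical chart]\label{lem:chart}
The map $x\mapsto\hat x$ is a diffeomorphism of $M_\xi$ onto $B_{r_0}$, and $\hat x=\exp_\xi^{-1}x+O(d(\xi,x)^3)$. On $M$ one has $Y=m\Theta+O(\varepsilon^2)$. For $x,\zeta\in M_\xi$ and $y\in M$,
\begin{gather}
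\frac{4\varepsilon^2\Gamma(x,y)}{\varrho(x)\varrho(y)}=|\Theta x-\Theta y|^2\bigl(1+O(\min\{\varrho(x),\varrho(y)\})\bigr),\label{eq:kernel}\\
d\nu_z(x)=(1+O(\varrho(x)))\,\Theta^*d\sigma,\qquad\varrho(x)\asymp\varepsilon^2|\Theta x-e|^{-2},\label{eq:measure}\\
U_{z'}(y)/U_z(y)=\beta_{k_z(z')}(\Theta y)\,(1+O(Q)),\qquad Q:=|\hat\zeta|^2+\delta^2+\varepsilon^2.\label{eq:other-bubble}
\end{gather}
All factors $1+O(\cdot)$ lie in $[\frac12,2]$.
\end{lemma}
The proof is in Appendix~\ref{app:chart}. Note that $\Theta$ maps $M\setminus M_\xi$ into a cap of radius $C\varepsilon$ about $e$. For $y\notin M_\xi$, the kernel of $\TT_z$ is at most $C\varepsilon^{2-n}G(x,y)$, and $d\nu_z(y)\le C\varepsilon^ndV_g$. Together with the lemma and \eqref{eq:log}, this gives
\begin{equation}\label{eq:approx}
\begin{gathered}
\TT_z1=1+O(\varepsilon^2\Lambda),\qquad q\TT_zY=Y+O(\varepsilon^2\Lambda),\\
\int Y\,d\nu_z=O(\varepsilon^2),\qquad\int Y\otimes Y\,d\nu_z=\frac{m^2}{n+1}\operatorname{Id}+O(\varepsilon^2).
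\end{gathered}
\end{equation}
It also shows that the kernel is uniformly bounded in $L^{n'}(\nu_z)$ in each variable. Hence $\|\TT_z\phi\|_{n'}\le C\|\phi\|_1$. Splitting the kernel at a large height, we obtain, for bounded $\phi$,
\begin{equation}\label{eq:split}
0\le\phi\le C\TT_z\phi+h\quad\Longrightarrow\quad\|\phi\|_\infty\le C'(\|\phi\|_1+\|h\|_\infty).
\end{equation}

\begin{lemma}[Uniform projected inverse]\label{lem:linear}
Let $r\in\{1,\infty\}$, $h\in L^r$, and $\mathbf d\in\R^{n+1}$. The system
\[
\phi=\TT_z(q\phi+\cc\cdot Y)+h,\qquad\int\phi Y\,d\nu_z=\mathbf d
\]
has a unique solution $(\phi,\cc)$, and $\|\phi\|_r+|\cc|\le C(\|h\|_r+|\mathbf d|)$.
\end{lemma}
\begin{proof}
Suppose that $\|\phi\|_1+|\cc|=1$, $\|h\|_1+|\mathbf d|\to0$, and $\varepsilon\to0$ along a sequence. The functions $\phi-h$ are bounded in $L^{n'}$, so $\phi$ has vanishing mass outside $M_\xi$. The operator $\TT_0$ is compact from measures to $L^1$. By Lemma~\ref{lem:chart}, a subsequence of $(\phi\circ\Theta^{-1},\cc)$ therefore converges in $L^1(S^n)\times\R^{n+1}$ to a nonzero solution of
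\[
\phi=\TT_0(q\phi+m\,\cc\cdot\theta),\qquad\int\phi\,\theta\,d\sigma=0 .
\]
Testing with $\theta$ gives $\cc=0$, and then $\phi=0$, a contradiction. This proves the estimate for $r=1$, and \eqref{eq:split} gives it for $r=\infty$. Existence follows from the Fredholm alternative.
\end{proof}

\subsection{Centers of a solution}
For a solution $u$, set $\PP u(z):=\int(u/U_z)\,d\nu_z$. We call $z$ a \emph{center} of $u$ if
\[
\nabla\PP u(z)=0\qquad\text{and}\qquad\|u/U_z-1\|_1\le\eta_0 .
\]
The first condition says that $\int(u/U_z)Y\,d\nu_z=0$. The second implies
\begin{equation}\label{eq:center-height}
\sup_{B_\varepsilon(\xi)}u\ge C^{-1}\varepsilon^{-m}.
\end{equation}
Thus the centers of a given solution form a compact subset of $M\times(0,\varepsilon_0]$.

The kernel of $\TT_z$ has a uniform positive lower bound, so $u/U_z\ge C^{-1}\|u/U_z\|_q^q$ on $M$. Integrating the $q$th power gives, for all solutions and all $z$,
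\begin{equation}\label{eq:universal}
\|u/U_z\|_q\le C .
\end{equation}

\begin{lemma}[Large values produce centers]\label{lem:centers}
If $u_j(p_j)\to\infty$, then along a subsequence $u_j$ has a center $z_j$ with $d(\xi_j,p_j)+\varepsilon_j\le Cu_j(p_j)^{-1/(2m)}$.
\end{lemma}
\begin{proof}
Put $r:=u_j(p_j)^{-1/(2m)}$, let $\xi$ maximize $(r-d(\cdot,p_j))^mu_j$ on $B_r(p_j)$, and let $\varepsilon:=u_j(\xi)^{-1/m}$. By elliptic estimates and \cite{CGS}, the rescalings of $u_j$ at $z$ converge locally uniformly to $U^0_{(0,1)}$. By \eqref{eq:universal}, $\|u_j/U_z-1\|_1\to0$. In the variable $k_z$, the functions $\PP u_j$ thus converge locally uniformly to $\PP1$. Their local maximum points near $z$ are centers.
\end{proof}

\subsection{The projected family and the balance of forces}
By \eqref{eq:approx}, Lemma~\ref{lem:linear}, and the contraction principle, there is a $C^1$ family $(f_z,\cc_z)$ with
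\begin{equation}\label{eq:projected}
f_z=\TT_z(f_z^q+\cc_z\cdot Y),\qquad\int f_zY\,d\nu_z=0,\qquad\|f_z-1\|_\infty+|\cc_z|\le C\varepsilon^2\Lambda .
\end{equation}
The \emph{reduced functional} is the volume deficit
\[
E(z):=1-\int f_z^{q+1}\,d\nu_z .
\]
The function $v:=U_zf_z$ satisfies $\int-vL_gv\,dV_g=n(n-2)\int v^{q+1}dV_g$. Differentiating this identity in $z$ and using the equation for $v$ gives $\partial_i\int v^{q+1}dV_g=n\int U_z^q(\cc_z\cdot Y)\partial_iv\,dV_g$. Differentiating the constraint then yields
\begin{equation}\label{eq:gradient}
\varepsilon\partial_iE=n\,\cc_z\cdot\int f_z\,(qY_iY+\varepsilon\partial_iY)\,d\nu_z .
\end{equation}
We have $\nabla^2_\xi\Gamma=2\operatorname{Id}+O(\Gamma)$. Hence, up to $O(\varepsilon^2)$, the vector $\varepsilon\partial_iY$ is the same quadratic polynomial in $Y$ as in Euclidean space. There, differentiating $\int Yd\nu_z=0$ shows that the integral in \eqref{eq:gradient} equals $-\int Y_iYd\nu_z$. Therefore
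\begin{equation}\label{eq:gradient-c}
\varepsilon\nabla E=-\frac{nm^2}{n+1}\,\cc_z+O(\varepsilon|\cc_z|).
\end{equation}

\begin{proposition}[Balance of forces]\label{prop:balance}
Let $z$ be a center of $u$, and set
\[
\psi:=u/U_z-f_z,\qquad\NN:=(f_z+\psi)^q-f_z^q-qf_z^{q-1}\psi\ge0,\qquad\eta:=\|\NN\|_1 .
\]
Then $\psi=\TT_z\psi_0$ for some $\psi_0$, and
\begin{gather}
\|\psi_0\|_1+\|\psi\|_{n'}+\|\psi^-\|_\infty\le C\eta,\label{eq:psi}\\
\varepsilon\nabla E(z)=-n\int\NN\,Y\,d\nu_z+O(\varepsilon\eta).\label{eq:balance}
\end{gather}
\end{proposition}
\begin{proof}
Take $\psi_0:=qf_z^{q-1}\psi+\NN-\cc_z\cdot Y$. Since $\int\psi Yd\nu_z=0$ and $f_z-1$ is small, Lemma~\ref{lem:linear} gives $\|\psi\|_1+|\cc_z|\le C\eta$. This bounds $\|\psi_0\|_1$ and $\|\psi\|_{n'}$. Since $\NN\ge0$, we have $\psi^-\le C\TT_z\psi^-+C|\cc_z|$, and \eqref{eq:split} completes \eqref{eq:psi}. By symmetry of $\TT_z$ and \eqref{eq:approx},
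\[
0=q\int\psi Y\,d\nu_z=\int\psi_0\,q\TT_zY\,d\nu_z=\int\NN Y\,d\nu_z-\frac{m^2}{n+1}\cc_z+O(\varepsilon\eta).
\]
Now use \eqref{eq:gradient-c}.
\end{proof}

\section{Estimates for the reduced functional}\label{sec:reduced}
Fix $p\in M$. The following expansion is proved in Appendix~\ref{app:expansion}.

\begin{proposition}[Expansion]\label{prop:expansion}
There are smooth functions $E_l,E_*$ near $p$ such that
\[
E^\flat:=\sum_{l=1}^{n-2}E_l(\xi)\varepsilon^l+E_*(\xi)\varepsilon^{n-2}\log\varepsilon
\]
satisfies $|E-E^\flat|+\varepsilon|\nabla(E-E^\flat)|\le C\varepsilon^{n-1}\Lambda^C$. One has $E_l=0$ for odd $l<n-2$.

Suppose that another closed manifold with positive Yamabe constant is isometric to $(M,g)$ near $p$, and has Green function $G'$ and reduced functional $E'$. Then $A:=G-G'$ is smooth near $(p,p)$, and
\begin{equation}\label{eq:two-metrics}
E-E'=c_nA(\xi,\xi)\varepsilon^{n-2}+O(\varepsilon^{n-1}\Lambda^C).
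\end{equation}
\end{proposition}

We use the positive mass theorem in the following form. A complete scalar-flat manifold with one end, asymptotically flat of order greater than $m$, has positive mass unless it is Euclidean space. This follows from \cite{BrendleWang} by the standard reduction and rigidity arguments \cite[\S10]{LeeParker}.

\begin{proposition}[Size]\label{prop:size}
Suppose that $(M,g)$ is not conformal to the round sphere. For $z$ near $(p,0)$,
\begin{equation}\label{eq:size}
C^{-1}\bigl(\varepsilon^{n-2}+\WW_g(\xi)^2\varepsilon^6\bigr)\le E(z)\le C\varepsilon^4,\qquad\varepsilon|\nabla E(z)|\le CE(z).
\end{equation}
Moreover, $E_*(\xi)\varepsilon^{n-2}=o(E(z))$ as $z\to(p,0)$.
\end{proposition}
\begin{proof}
\textbf{Normal form.}
Let $\mathcal CV:=\partial_iV_j+\partial_jV_i-\frac2n(\dv V)\delta_{ij}$ and $d_0:=\lfloor m\rfloor$. Among trace-free symmetric tensors whose entries are homogeneous polynomials of degree $l$, fix a complement $\mathcal V_l$ of the image of $\mathcal C$. Locally, this image is the kernel of the linearized Weyl operator \cite{GasquiGoldschmidt}. Hence $\mathcal V_1=0$. For the same reason, the $L^2(B_2\setminus B_1)$ distance to the image of $\mathcal C$ on smooth vector fields is a norm on $\bigoplus_{l=2}^{d_0}\mathcal V_l$.

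A substitution $x\mapsto x+V(x)$, with $V$ homogeneous of degree $l+1$, changes the trace-free part of the metric in degree $l$ by $\mathcal CV$. Applying such substitutions successively, we find coordinates centered at $\xi$, isometric at $\xi$, and smooth in $\xi$, in which $g$ is conformal to $\exp(h_\xi)$ with
\[
\operatorname{tr}h_\xi=0,\qquad h_\xi=H_\xi+O(|x|^{d_0+1}),\qquad H_\xi=\sum_{l=2}^{d_0}H^{(l)}_\xi,\quad H^{(l)}_\xi\in\mathcal V_l .
\]
Set
\[
\mathcal S:=\sum_{l=2}^{d_0}|H_\xi^{(l)}|^2\,\varepsilon^{n-2}\int_\varepsilon^\rho r^{2l+1-n}dr,
\]
where $\rho$ is small. Below, $z$ is close to $(p,0)$ depending on $\rho$, constants do not depend on $\rho$, and $o(1)$ denotes quantities that become arbitrarily small with these choices.

\textbf{A model on the sphere.}
Let $\chi_0\in C_c^\infty(B_2)$ equal one on $B_1$. Let $g_\rho$ be a metric on $\R^n\cup\{\infty\}$ that is conformal to $\exp(\chi_0(x/\rho)h_p)$ and equal to $g$ on $B_\rho$. Denote its reduced functional by $E'$. We claim that
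\begin{equation}\label{eq:model-size}
C^{-1}\mathcal S-C\rho\,\varepsilon^{n-2}\le E'(z')\le C\mathcal S+C\rho\,\varepsilon^{n-2}\qquad\text{if }|z'-z|\le\varepsilon/2 .
\end{equation}
Extend the change to the coordinates at $\xi$ to a diffeomorphism supported in $B_\rho$ that tends to the identity as $\xi\to p$. Then $g_\rho$ is conformal to $\exp(h)$, where $h$ is trace-free, is supported in $B_{2\rho}$, and has Taylor polynomial $H_\xi$. It converges smoothly to $\chi_0(x/\rho)h_p$ as $\xi\to p$.

The tensor $h(\rho\,\cdot)$ is small in every $C^k$ norm, so the Green function of $\exp(h)$ is $(1+o(1))|x-y|^{2-n}$. Relative to $\exp(h)$, the projected solution at $z'$ therefore equals $(1+o(1))U^0_{z'}$, uniformly on $\R^n$. Likewise its constraints are close to the Euclidean ones. Some Euclidean bubble $(1+o(1))U^0_{z'}$ thus satisfies them exactly. Let $g_S$ be the round metric of this bubble. The projected solution defines the metric $(1+\phi)^{4/(n-2)}g_Se^h$, where $\phi$ satisfies $n+1$ homogeneous linear constraints that are close to orthogonality to the first spherical harmonics. In the norms of $g_S$,
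\[
\|\phi\|_{L^\infty}+\|h\|_{L^\infty}+\|\nabla h\|_{L^n}=o(1).
\]

Let $J(h,\phi)$ be the value of $\frac{n-2}{4(n-1)}\int R\,dV-(n-2)^2\operatorname{Vol}$ at this metric. Then $J=2(n-2)\mathsf v(1-E'(z'))$, and $\phi$ is a constrained critical point. Let $J_2$ be the quadratic part of $J$ at its critical point $(0,0)$. After one integration by parts, the integrand of $J$ is a polynomial of degree two in $(\nabla h,\nabla\phi)$, with coefficients smooth in $(h,\phi)$. The inequalities of H\"older and Sobolev give
\[
|J-J(0,0)-J_2|\le o(1)\|(h,\phi)\|_{H^1}^2,\quad\|\partial_\phi(J-J_2)\|_{H^{-1}}\le o(1)\|(h,\phi)\|_{H^1}.
\]
Write $h=h^{TT}+\mathcal CV$, with $h^{TT}$ transverse and trace-free for $g_S$. Here tensors are regarded as endomorphisms, so $\mathcal C$ is conformally invariant. The second variation formula on the round sphere \cite[Chapter~4]{Besse} gives
\[
J_2(h,\phi)=J_2(h^{TT},0)+J_2(0,\phi-\phi_V),\qquad-J_2(h^{TT},0)\asymp\|h^{TT}\|_{H^1}^2,
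\]
where $\phi_V$ is a multiple of $\dv_{g_S}V$. Adding a conformal field to $V$, we may assume that $\phi_V$ satisfies the constraints; then $\|\phi_V\|_{H^1}\le C\|h\|_{H^1}$. The form $J_2(0,\cdot)$ is uniformly nondegenerate under the constraints. Hence $\|\phi-\phi_V\|_{H^1}=o(1)\|h\|_{H^1}$, and
\[
2(n-2)\mathsf v\,E'(z')=-J_2(h^{TT},0)+o(1)\|h\|^2_{H^1}.
\]

Since $2d_0+4-n\ge1$,
\[
\|h\|_{H^1}^2\le C\int\frac{\varepsilon^{n-2}\bigl(|h|^2+(\varepsilon+|x|)^2|\partial h|^2\bigr)}{(\varepsilon+|x|)^{2n-2}}\,dx\le C\mathcal S+C\rho\,\varepsilon^{n-2}.
\]
Hardy's inequality on the sphere gives
\[
\int\varepsilon^{n-2}(\varepsilon+|x|)^{2-2n}|h^{TT}|^2dx\le C\|h^{TT}\|_{H^1}^2 .
\]
For $\varepsilon\le r\le\rho/4$, the norm property above shows that the mean of $|h^{TT}|^2$ on $B_{2r}\setminus B_r$ is at least $C^{-1}\sum|H^{(l)}_\xi|^2r^{2l}-Cr^{2d_0+2}$. Summing over dyadic $r$ proves \eqref{eq:model-size}.

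\textbf{The mass.}
Suppose that $H_p=0$. In the variable $x/|x|^2$, the metric $|x|^{-4}\exp(\chi_0(x/\rho)h_p)$ converges to the Euclidean metric as $\rho\to0$, in the weighted H\"older norms with decay $m+\frac14$. The Laplacian is invertible in these spaces \cite[\S9]{LeeParker}. Hence the scalar-flat conformal metric $G'(p,\cdot)^{4/(n-2)}g_\rho$ converges in the same sense. By scalar flatness, its mass is the integral of an expression quadratic in the perturbation, so the mass tends to zero.

Near infinity, the metric $G(p,\cdot)^{4/(n-2)}g$ differs from this one by the conformal factor $(1+A(p,p)|x|^{n-2}+O(|x|^{n-1}))^{4/(n-2)}$. It is therefore asymptotically flat of order $m+\frac14$, and the two masses differ by $c_nA(p,p)$. Its mass is positive and independent of $\rho$. Thus $A(p,p)$ has a positive lower bound as $\rho\to0$.

\textbf{Conclusion.}
If $H_p\ne0$, then $\mathcal S/\varepsilon^{n-2}\to\infty$ as $z\to(p,0)$. In both cases, after $\rho$ is fixed, \eqref{eq:two-metrics} and \eqref{eq:model-size} give
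\[
E(z')\asymp\mathcal S+\varepsilon^{n-2}\qquad\text{for }|z'-z|\le\varepsilon/2 .
\]
Since $\WW_g(\xi)\le C(|H^{(2)}_\xi|+|H^{(3)}_\xi|)$, the bounds for $E$ follow. On this ball, rescaled to unit size, Proposition~\ref{prop:expansion} shows that $E$ lies within $C\varepsilon^{n-1}\Lambda^C$ in $C^1$ of a fixed finite-dimensional space. Equivalence of norms gives the gradient bound. The last assertion is clear if $H_p\ne0$. If $H_p=0$, then $E(p,\varepsilon)=O(\varepsilon^{n-2})$, so $E_*(p)=0$ and the assertion follows.
\end{proof}

\section{A reflection principle}\label{sec:reflection}

\subsection{A supersolution of the linearized equation}
Let $B\subset\R^n$ be an open ball or half-space, and let $\widehat B\subset\HH$ be the open hyperbolic half-space above it. Let $D$ be a defining function of $B$, positive in $B$, that is affine or a multiple of $\lambda^2-|x-x_0|^2$.

\begin{lemma}[Limit solutions]\label{lem:flat}
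Let $\kappa\ge0$, and let $u>0$ be superharmonic on $\R^n$ with $-\Delta u\ge\kappa n(n-2)u^q$. Assume that $u$ is smooth and satisfies equality in $B$, and that $u$ is not a multiple of $U^0_z$ with $z\in\widehat B$. Set
\[
\ell:=u^{-1/m},\qquad P:=\frac{|\nabla\ell|^2+4\kappa}\ell,\qquad I:=\nabla D\cdot\nabla\ell-\frac12DP-\frac1n\ell\Delta D .
\]
Then $I\ge0$ in $B$, and
\begin{equation}\label{eq:omega-identity}
\bigl(-\Delta-\kappa n(n+2)u^{q-1}\bigr)(D\ell^{-n/2})=n\ell^{-n/2-1}I .
\end{equation}
If $\kappa>0$ and $I\equiv0$, then $u$ is a multiple of $U^0_z$ with $z\in\partial\widehat B$.
\end{lemma}
\begin{proof}
In $B$ the equation reads $\Delta\ell=\frac n2P$, and \eqref{eq:omega-identity} follows by differentiation. Let $\mathring H:=\nabla^2\ell-\frac12P\operatorname{Id}$, which is trace-free. Then $\nabla P=2\mathring H\nabla\ell/\ell$. Consequently $\dv(\ell^{1-n}\mathring H)=0$ and $\ell\nabla I=\mathring H(\ell\nabla D-D\nabla\ell)$. Thus
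\begin{equation}\label{eq:obata}
\dv(\ell^{2-n}\nabla I)=-\ell^{1-n}D|\mathring H|^2\le0 .
\end{equation}

Consider the balls $B_\lambda\Subset B$ about a point of $B$, taken as origin. The Kelvin transform $u_\lambda(x):=(\lambda/|x|)^{n-2}u(\lambda^2x/|x|^2)$ is a supersolution in $B_\lambda$, including at $0$. By convexity, $w:=u_\lambda-u$ satisfies
\[
\bigl(-\Delta-\kappa n(n+2)u^{q-1}\bigr)w\ge0\quad\text{in }B_\lambda .
\]
It is smooth near $\partial B_\lambda$ and vanishes on $\partial B_\lambda$. The first Dirichlet eigenvalue of this operator is positive for small $\lambda$. If it reached zero, then $\kappa>0$, and testing with the eigenfunction would give $w\equiv0$ by strict convexity. Then $u$ would be an entire solution, hence by \cite{CGS} a bubble centered in $\widehat B$, which is excluded. So the eigenvalue stays positive, and $w\ge0$ for every such ball.

In particular $x\cdot\nabla u+mu\ge0$ on $\partial B_\lambda$. This says that the function $I$ formed with $(\lambda^2-|x|^2)/2$ in place of $D$ is nonnegative on $\partial B_\lambda$. By \eqref{eq:obata} it is nonnegative in $B_\lambda$. Exhausting $B$ by balls gives $I\ge0$, and shows that the reflection of $u$ in $\partial B$ is at least $u$ in $B$.

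If $\kappa>0$ and $I\equiv0$, then $\mathring H=0$. So $u$ agrees in $B$ with an entire solution $U$, and $I=0$ places the center of $U$ on $\partial\widehat B$. The reflection inequality gives $u\ge U$ on $\R^n$. Then $u-U$ is superharmonic, nonnegative, and zero in $B$. Hence $u=U$.
\end{proof}

\subsection{The perturbed equation}
Fix $\vartheta\in(0,1)$. Consider a sequence of numbers $\varepsilon\to0$, unit vectors $a\in S^n$, and functions $F=\TT_0\mu$ with $\mu\ge0$. Put $\tau:=\varepsilon^{1-\vartheta}$. We assume that $a\cdot e\ge2\tau$ and that the following conditions hold.
\begin{itemize}
\item[(R1)] On $\{|\theta-e|>C\varepsilon\}$, the function $F$ is continuous and $\mu=\KK F^q\sigma$, with $|\KK-1|\le C\varepsilon^2|\theta-e|^{-2}$. We set $\KK:=0$ elsewhere.
\item[(R2)] $\|F-1\|_{L^1}\le2\eta_0$ and $|\nabla\PP F(0)|\le C\varepsilon$.
\item[(R3)] There is no subsequence along which $\PP F$ has local maximum points $k$ with $a\cdot k<\tau$, $|k|\to1$, and $\int|F/\beta_k-1|\,\beta_k^{q+1}d\sigma\to0$.
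\end{itemize}

\begin{proposition}[Approximate reflection]\label{prop:reflection}
Along a subsequence there are $s\in[\tau/4,\tau/2]$ with the following properties. Let $b:=s-a\cdot\theta$ and $\Omega:=\{b>0\}$, and let $\iota$ be the conformal reflection in $\partial\Omega$. Then $F\to1$ uniformly on $\{b\ge b_0\}$ for every $b_0>0$, and
\begin{gather}
F^{q-1}\le C(b+\tau)^{-2},\qquad F\circ\iota\ge(1-C\tau)F\qquad\text{on }\Omega,\label{eq:refl-pointwise}\\
\int_\Omega b\,|F\circ\iota-F|\,d\sigma=o(\tau).\label{eq:refl-integral}
\end{gather}
\end{proposition}
\begin{proof}
Project stereographically from $a$, and dilate so that $\{a\cdot\theta<\tau\}$ becomes $B_1$. The constant function $1$ becomes a bubble $U_*=U^0_{(0,\delta_*)}$. In this proof, write $u:=U_*F$ and $\PP u(z'):=\mathsf v^{-1}\int u\,(U^0_{z'})^qdx$. The function $u$ is superharmonic, $-\Delta u\ge n(n-2)\KK u^q$, and equality holds in $B_1$.

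The caps $\Omega$ become balls $B_\lambda$ with $1-\lambda\asymp\lambda-\delta_*\asymp\tau$. On them $b\asymp\lambda-|x|$, so we may replace $b$ by $\lambda-|x|$. Put
\[
D:=(1-|x|^2)/2,\qquad V:=n(n+2)u^{q-1}.
\]
On $B_1$ we have $u\ge C^{-1}$ and $|\KK-1|\le C\varepsilon^2(D+\tau)^{-2}=o(1)$.

\medskip\noindent\textbf{Step 1: Blow-up limits.}
Suppose that rescalings $r^mu(x_0+r\,\cdot)$ converge in $L^1_{\rm loc}$ to a bubble. On the sphere they are potentials of measures of bounded mass, hence uniformly integrable. So they converge in the $L^1$ sense of (R3), and their transforms $\PP$ converge locally uniformly. In particular these transforms have local maximum points tending to the center of the bubble.

It follows that
\begin{equation}\label{eq:type-one}
D^2V\le C\qquad\text{on }B_1 .
\end{equation}
Otherwise, rescaling at a maximum point of $(1-|x|)^mu$ would give a bubble of scale $o(1-|x_0|)$, contrary to (R3). By \eqref{eq:type-one} and Harnack's inequality, $|\nabla u|\le Cu/D$ on $B_1$.

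Let $x_0\in B_1$ be any sequence and $r:=1-|x_0|$. After passing to a subsequence, $(B_1-x_0)/r$ converges to a ball or half-space $B$. The functions $u(x_0+r\,\cdot)/u(x_0)$ converge in $L^1_{\rm loc}(\R^n)$ and in $C^1_{\rm loc}(B)$. The rescaled $\KK$ tends to $1$ almost everywhere, because $e$ has distance at least $\tau\gg\varepsilon$ from the cap.

By Fatou's lemma, the limit satisfies the inequality of Lemma~\ref{lem:flat}, with $\kappa=\lim r^2u(x_0)^{q-1}$. It is not a bubble centered in $\widehat B$. If $r\to0$, this follows from (R3). If $r\not\to0$, we would have $F\to\beta_k$; then (R2) and the choice of $\eta_0$ give $k=0$, which corresponds to a point of $\partial\widehat B$. Thus Lemma~\ref{lem:flat} applies to all these limits. Hence the function $I$ formed from $u$ and $D$, with $\kappa=1$, satisfies $DI/\ell\ge-o(1)$ uniformly on $B_1$.

\medskip\noindent\textbf{Step 2: The weight.}
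The factor $\KK$ adds the term $n^2(\KK-1)u^{q-1}D\ell^{-n/2}$ to the right side of \eqref{eq:omega-identity}. Therefore
\begin{equation}\label{eq:almost-super}
-\Delta(D\ell^{-n/2})\ge\bigl(V-o(1)D^{-2}\bigr)D\ell^{-n/2}.
\end{equation}
Also $-\Delta D^{1/2}\ge\frac14D^{-3/2}$. Choose $\alpha\to0$ so slowly that both $\varepsilon':=\varepsilon^{\vartheta/2}$ and the term $o(1)$ in \eqref{eq:almost-super} are $o(\alpha)$. By concavity of the geometric mean, $\omega:=(D\ell^{-n/2})^{1-\alpha}D^{\alpha/2}$ satisfies
\begin{equation}\label{eq:omega}
-\Delta\omega\ge\Bigl((1-\alpha)V+\frac\alpha{5D^2}\Bigr)\omega,\qquad C^{-1}Du\le\omega\le Cu .
\end{equation}

\medskip\noindent\textbf{Step 3: The choice of the sphere.}
Let $w_\lambda:=u_\lambda-u$ and $\DD_\lambda:=\sup_{B_\lambda}w_\lambda^-/\omega$. For $z'=(\zeta,\delta)\in\HH$ with $|z'|=\lambda$, inversion in $\partial B_\lambda$ gives
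\begin{equation}\label{eq:radial}
z'\cdot\nabla\PP u(z')=c_n\int_{B_\lambda}w_\lambda(U^0_{z'})^{q-1}Z\,dx,\qquad Z:=\frac{\lambda^2-|x|^2}{\delta^2+|x-\zeta|^2}\,U^0_{z'} .
\end{equation}
Here $-\Delta Z=n(n+2)(U^0_{z'})^{q-1}Z$. By (R2), the left side at $z'=(0,\lambda)$ lies between $-C\tau$ and $-\tau/C$. Since $\int_{B_1}\omega\le C$ and $w_\lambda^-\le u$, we obtain
\begin{equation}\label{eq:D-range}
\tau/C\le\DD_\lambda\le C/\tau .
\end{equation}
Divide the admissible range of $\lambda$ into $\lceil8/\vartheta\rceil$ equal parts. By \eqref{eq:D-range}, there are consecutive division points $\lambda<\lambda'$ with
\begin{equation}\label{eq:pigeon}
\DD_{\lambda'}\le\varepsilon^{-\vartheta/4}\DD_\lambda .
\end{equation}
Fix this $\lambda$, which determines $s$, and write $w:=w_\lambda$ and $\DD:=\DD_\lambda$.

\medskip\noindent\textbf{Step 4: Absorbing the error.}
Let $K$ be the Dirichlet Green operator of $B_\lambda$. Set
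\[
S:=K\bigl[(-\Delta w)^+\bigr],\qquad T:=K(Vw^-),\qquad\chi(x):=\varepsilon^2(\varepsilon+|x-x_e|)^{-2},
\]
where $x_e\in B_\lambda$ corresponds to $\iota e$. On $B_\lambda$, both $|\KK-1|$ and $|\KK\circ\iota-1|$ are at most $C\chi$. By convexity, $(-\Delta w)^-\le Vw^-+C\chi u^q$. Hence
\[
S-T-CK(\chi u^q)\le w\le S .
\]
We will show that
\begin{equation}\label{eq:absorbed}
w\ge\tfrac12S-T-\varepsilon'\DD\omega .
\end{equation}

Every nonnegative superharmonic function $H$ on $B_\lambda$ satisfies
\begin{gather}
K(\chi H/b)\le C\varepsilon H,\label{eq:3G}\\
\avg_{B_{b(y)/2}(y)}H\le C\,\frac{b(y)}{b(x)}H(x)\qquad\text{for $y$ on the segment }[0,x].\label{eq:hopf}
\end{gather}
It suffices to check this for $H=K(\cdot,x')$. The explicit Green function satisfies
\[
K(x,y)\asymp b(x)b(y)|x-y|^{2-n}(|x-y|+b(y))^{-2},
\]
which gives \eqref{eq:hopf}. Since one of $|x-y|$ and $|y-x'|$ is at least $|x-x'|/2$, it also gives
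\[
K(x,y)K(y,x')/b(y)\le CK(x,x')\bigl(|x-y|^{1-n}+|y-x'|^{1-n}\bigr).
\]
Then \eqref{eq:3G} follows from $\int\chi(y)|x-y|^{1-n}dy\le C\varepsilon$.

Let $t:=(\lambda'/\lambda)^2$, so that $t-1\asymp\tau$, and let $\varphi(x):=t^mu(tx)-u(x)$. Whenever $|tx|<\lambda'$,
\[
\varphi(x)=w(x)-t^mw_{\lambda'}(tx).
\]
Thus $\varphi^+\le CH$ there, where $H:=S+\DD_{\lambda'}\omega$ is superharmonic. In the same region, $|\Delta\varphi|\le CD^{-2}(|\varphi|+\varepsilon^2u^q)$.

Let $b(x)\ge C_1\tau$, with $C_1$ large. The local maximum principle and \eqref{eq:hopf} give
\[
\varphi^+(y)\le Cb(y)H(x)/b(x)+C\varepsilon^2u(y)^q\qquad\text{for }y\in[0,x].
\]
By \eqref{eq:type-one}, $u(ty)^q-u(y)^q\le Cb(y)^{-2}\varphi^+(y)$. Sum this over the points $y_i=t^{-i}y$, $i\ge1$, until they enter $B_{1/2}$, where $u\le C$. Since $b(y_i)\ge i\tau/C$, we find
\[
\max_{[0,x]}u^q\le C+\frac{C\Lambda}\tau\,\frac{H(x)}{b(x)}+\frac{C\varepsilon^2}{\tau^2}\max_{[0,x]}u^q .
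\]
The last term is absorbed on the left. The constant is absorbed by the middle term, since $H\ge\tau b/C$ by \eqref{eq:omega} and \eqref{eq:D-range}. Therefore $u^q\le C\Lambda H/(\tau b)$ where $b\ge C_1\tau$.

If $b(x)<C_1\tau$, apply the same argument on the part of $[0,x]$ where $b\ge C_1\tau$, and then use Harnack's inequality for $u$. So the bound holds on all of $B_\lambda$. By \eqref{eq:3G},
\[
K(\chi u^q)\le C\Lambda\varepsilon^\vartheta(S+\DD_{\lambda'}\omega).
\]
Together with \eqref{eq:pigeon}, this proves \eqref{eq:absorbed}.

\medskip\noindent\textbf{Step 5: The point of largest violation.}
Let $\DD_1:=\max T/\omega$, attained at an interior point $x_0$ of $B_\lambda$. By \eqref{eq:absorbed}, $\DD_1\ge(1-\varepsilon')\DD$, so $w^-\le(1+2\varepsilon')\DD_1\omega$. The function $\omega-T/\DD_1$ is nonnegative and vanishes at $x_0$, and
\begin{equation}\label{eq:two-terms}
-\Delta(\omega-T/\DD_1)=(-\Delta\omega-V\omega)+V(\omega-w^-/\DD_1).
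\end{equation}
If $D^2V<\frac1{10}$ at $x_0$, the right side is positive near $x_0$ by \eqref{eq:omega}, which is impossible. So the limit of Step~1 at $x_0$ has $\kappa>0$.

Rescale at $x_0$ by $r=1-|x_0|$, and divide $\omega,w,S,T$ by $\omega(x_0)$. Then $\omega$ converges to a positive multiple $\omega_\infty$ of the function $D\ell^{-n/2}$ of the limit. Both terms on the right of \eqref{eq:two-terms} are at least $-o(1)$ on compact subsets of $B$. On such subsets the functions $T/\DD_1$ are uniformly Lipschitz up to the rescaled sphere $\partial B_\lambda$, where they vanish.

Hence $\omega-T/\DD_1$ converges to a nonnegative superharmonic function with an interior zero. This limit vanishes identically. As $\omega_\infty>0$ in $B$, the rescaled balls $B_\lambda$ converge to all of $B$. Both terms in \eqref{eq:two-terms} now tend to zero in $L^1_{\rm loc}(B)$. The first gives $I\equiv0$ in the limit, so the limit is a bubble centered at some $z_\infty\in\partial\widehat B$. The second gives
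\begin{equation}\label{eq:w-minus}
w^-/\DD_1\longrightarrow\omega_\infty\qquad\text{in }L^1_{\rm loc}(B).
\end{equation}

On $\{w<0\}$, \eqref{eq:absorbed} gives $\frac12S\le T+\varepsilon'\DD\omega-w^-$. Thus $S(x_1)=o(\DD_1)$ at some points $x_1$ in a fixed compact subset of $B$. Let $z'$ lie on the rescaled hemisphere $\{|z'|=\lambda\}$ and in a fixed compact neighborhood $\mathcal O$ of $z_\infty$. Normalize the rescaled $Z$ to equal one at the origin. The bound for the Green function shows that $Z\le CK(x_1,\cdot)$. Consequently
\begin{equation}\label{eq:w-plus}
\int w^+(U^0_{z'})^{q-1}Z\le\int S\,(U^0_{z'})^{q-1}Z=c_n\int Z\,(-\Delta w)^+\le CS(x_1)=o(\DD_1).
\end{equation}
By \eqref{eq:radial}, \eqref{eq:w-minus}, and \eqref{eq:w-plus}, the outward derivative of $\PP u$ is negative at all these points $z'$. The maximum points of $\PP u$ on $\mathcal O\cap\{|z'|\le\lambda\}$ tend to $z_\infty$, and they cannot lie on the hemisphere. They are therefore local maximum points with $|z'|<\lambda$. By (R3), $r$ is bounded away from zero.

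\medskip\noindent\textbf{Step 6: Conclusion.}
We may now undo the rescaling. As in Step~1, (R2) shows that $F\to1$ in $L^1(S^n)$ and locally uniformly in $B_1$. So $\omega\to\omega_\infty:=D(1+|x|^2)^{-n/2}$. From \eqref{eq:w-minus}, \eqref{eq:w-plus}, and $w^-\le C\DD_1u$, we get
\[
\int_{B_\lambda}b\,|w+\DD_1\omega_\infty|\,dx=o(\DD_1).
\]
Formula \eqref{eq:radial} at $(0,\lambda)$ gives $\DD_1\le C\tau$, and hence $w\ge-C\tau u$. Moreover $u_\lambda=(U_*)_\lambda\,F\circ\iota$, and
\[
w_*:=(U_*)_\lambda-U_*=-\DD_*\omega_\infty+O(\tau^2)
\]
for a number $\DD_*\asymp\tau$. Together with \eqref{eq:type-one}, this proves \eqref{eq:refl-pointwise}.

The function $\PP(u-U_*)$ tends to zero in $C^2_{\rm loc}$ and has gradient $O(\varepsilon)$ at $(0,\delta_*)$. Its gradient at $(0,\lambda)$ is therefore $o(\tau)$. Applying \eqref{eq:radial} to $u$ and to $U_*$ gives $\DD_1=\DD_*+o(\tau)$, so $\int b|w-w_*|=o(\tau)$. Finally,
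\[
w-w_*=(U_*)_\lambda(F\circ\iota-F)+w_*(F-1),
\]
which proves \eqref{eq:refl-integral}.
\end{proof}

\section{The force on an extremal bubble}\label{sec:force}
We now transfer Proposition~\ref{prop:reflection} to $M$.

\begin{proposition}[Direction of the force]\label{prop:force}
Fix $\vartheta\in(0,1)$. Let $z$ be centers of a sequence of solutions $u$, with $\varepsilon\to0$, and put $\tau:=\varepsilon^{1-\vartheta}$. Let $a$ be unit vectors such that $a\cdot e\ge2\tau$, and such that
\begin{equation}\label{eq:extremal}
a\cdot k_z(z')\ge2\tau
\end{equation}
for every center $z'=(\zeta,\delta)$ with $\zeta\in M_\xi$ and $|k_z(z')|\ge\frac12$. Then $a\cdot\nabla E(z)\le0$ along a subsequence.
\end{proposition}
\begin{proof}
\textbf{The spherical model.}
Let $\mu:=\Theta_*((u/U_z)^q\nu_z)$ and $F:=\TT_0\mu$. By \eqref{eq:kernel},
\begin{equation}\label{eq:u-F}
u/U_z=(1+O(\varrho))\,F\circ\Theta\qquad\text{on }M_\xi .
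\end{equation}
With \eqref{eq:measure} this gives (R1). By \eqref{eq:universal}, both $u/U_z$ and $F$ are uniformly integrable, so $\|F-1\|_{L^1}\le\eta_0+o(1)$. By \eqref{eq:approx},
\[
\nabla\PP F(0)=m\int\theta\,d\mu=\int(u/U_z)^q\,q\TT_zY\,d\nu_z+O(\varepsilon)=O(\varepsilon),
\]
because $z$ is a center. This proves (R2).

Suppose that (R3) fails at points $k$. Then $|k-e|\ge\tau$. Writing $k=k_z(z')$, we have $|k-e|^2\le4\varepsilon^2/Q$, with $Q$ as in \eqref{eq:other-bubble}. So $Q\le4\varepsilon^{2\vartheta}$, and in particular $z'$ is well defined. Let $z''$ be such that $k_z(z'')$ lies in the hyperbolic unit ball about $k$. By \eqref{eq:approx} at $z''$ and by \eqref{eq:other-bubble},
\[
\PP u(z'')=\int(u/U_{z''})^q\,\TT_{z''}1\,d\nu_{z''}=\PP F(k_z(z''))+O(Q\Lambda).
\]
After a conformal map moving $k$ to $0$, the functions $\PP F$ converge in $C^2_{\rm loc}$ to $\PP1$. Hence $\PP u$ has a local maximum point $z''$ for which $k_z(z'')$ is within hyperbolic distance $C(Q\Lambda)^{1/2}$ of $k$. By \eqref{eq:u-F}, \eqref{eq:other-bubble}, and \eqref{eq:universal}, $u/U_{z''}\to1$ in $L^1(\nu_{z''})$. Thus $z''$ is a center. The derivative of $k_z$ in $(\hat\zeta,\delta)$ is $O(\varepsilon/Q)$, so
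\[
|k_z(z'')-k|\le C\frac\varepsilon Q\,\delta\,(Q\Lambda)^{1/2}\le C\varepsilon\Lambda^{1/2}=o(\tau).
\]
This contradicts \eqref{eq:extremal}. So Proposition~\ref{prop:reflection} applies, and we use its notation.

\medskip\noindent\textbf{The sign of the force.}
By \eqref{eq:balance}, and since $Y=m\Theta+O(\varepsilon^2)$ and $s\ge\tau/4$, it suffices to prove
\begin{equation}\label{eq:goal}
\int_M\NN\,(a\cdot\Theta-s)\,d\nu_z\ge-o(\tau)\eta .
\end{equation}
The integrand is nonnegative outside $M_\xi$, so we discard that region and identify $M_\xi$ with its image. Put
\[
h:=\frac u{U_zf_z},\qquad\Phi(h):=h^q-1-q(h-1),\qquad\chi:=\varepsilon^2(\varepsilon+|\iota\theta-e|)^{-2}.
\]
Then $\NN d\nu_z=\mathcal J\Phi(h)d\sigma$. The factors $\mathcal J$ and $h/F$ lie between positive constants and equal $1+O(\Lambda\varrho)$. Set $\mathcal J:=0$ off $\Theta(M_\xi)$. On $\Omega$, both $\varrho$ and $\varrho\circ\iota$ are at most $C\chi$, and $\chi\ge C^{-1}$ where $\mathcal J\circ\iota=0$.

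The conformal factor of $\iota$ is $1+O(\tau)$, and $b\circ\iota=-(1+O(\tau))b$. Thus the left side of \eqref{eq:goal} is at least
\[
\int_\Omega b\,\bigl[(1-C\tau)(\mathcal J\Phi(h))\circ\iota-\mathcal J\Phi(h)\bigr]d\sigma .
\]
We have $\Phi\ge0$ and $\Phi(h\circ\iota)\ge\Phi(h)+\Phi'(h)(h\circ\iota-h)$. The last integral is therefore at least $-C(I_1+I_2+I_3)$, where
\begin{gather*}
I_1:=\tau\int_\Omega b\,\Phi(h),\qquad I_2:=\Lambda\int_\Omega b\chi\bigl(\Phi(h)+h|\Phi'(h)|\bigr),\\
I_3:=\int_\Omega b\,\bigl(\Phi'(h)(F-F\circ\iota)\bigr)^+ .
\end{gather*}
Since $1<q<2$,
\[
|\Phi'(h)|\le C|h-1|,\qquad h|\Phi'(h)|\le C(\Phi(h)+|h-1|)\le C(1+h^{q-1})|h-1| .
\]
By \eqref{eq:psi}, $\int_\Omega(\Phi(h)+|h-1|)\le C\eta$. Let $b_0>0$ be small.

In $I_1$, the region $\{b\le b_0\}$ contributes at most $Cb_0\tau\eta$. On the rest, $h\to1$ uniformly, so $\Phi(h)=o(1)|h-1|$ and the contribution is $o(\tau)\eta$.

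For $I_2$, use \eqref{eq:refl-pointwise}, the representation $\psi=\TT_z\psi_0$, and \eqref{eq:log}:
\[
I_2\le\frac{C\Lambda}\tau\int_\Omega\chi|\psi|\le\frac{C\Lambda^2\varepsilon^2}\tau\,\eta=o(\tau)\eta .
\]

In $I_3$, the region $\{h<1\}$ contributes $o(\tau)\eta$, by \eqref{eq:refl-integral} and $\|\psi^-\|_\infty\le C\eta$. The region $\{h\ge1,\ b\le b_0\}$ contributes at most $Cb_0\tau\eta$, by \eqref{eq:refl-pointwise}. On the remaining region, $(F-F\circ\iota)^+/\tau$ is bounded and tends to zero in $L^1$, while $\|\psi\|_{n'}\le C\eta$. So this region contributes $o(\tau)\eta$. Letting $b_0\to0$ proves \eqref{eq:goal}.
\end{proof}

\section{Selection of a bubble and proofs of the main results}\label{sec:selection}

\subsection{A derivation on sequences}
Fix a free ultrafilter on $\mathbb N$ and positive numbers $t=(t_j)$ tending to zero. In this subsection and the next, limits are taken along the ultrafilter. Relations between sequences are required to hold for a set of indices belonging to it. For a sequence $x$ of numbers or vectors, let
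\[
\ord x:=\lim\frac{\log|x_j|}{\log t_j}\in[-\infty,\infty].
\]
Robinson's asymptotic field is $\mathbb F:=\{\ord>-\infty\}/\{\ord=\infty\}$. It is real closed and spherically complete for the valuation $\ord$ \cite{Luxemburg}. By Kaplansky's theorem \cite{Kaplansky}, it is isomorphic, as a valued field over $\R$, to a field of Hahn series $\sum_{r\in\R}x_rt^r$; see \cite{TodorovWolf}. Here the series have well-ordered support, the coefficients lie in a field containing $\R$, and $\ord$ is the least exponent.

The operator $\partial:=t\,d/dt$ on these series is an $\R$-linear derivation of $\mathbb F$. For every real $s$,
\begin{equation}\label{eq:derivation}
\ord x\ge s\quad\Longrightarrow\quad\ord(\partial x-sx)>s .
\end{equation}
For a sequence $x$, we write $\partial x$ for any representative, and we apply $\partial$ to vectors componentwise.

Use normal coordinates at $p$, and let $g(\xi)$ be the matrix of the metric. Set $\mathbf w(\xi):=g(\xi)\partial\xi$. If $\xi$ and $\zeta$ have positive order, \eqref{eq:derivation} and $g(0)=\operatorname{Id}$ give
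\begin{equation}\label{eq:velocity}
\ord(\zeta-\xi)\ge s\quad\Longrightarrow\quad\ord\bigl(\mathbf w(\zeta)-\mathbf w(\xi)-s(\zeta-\xi)\bigr)>s .
\end{equation}

\begin{lemma}[Selection principle]\label{lem:selection}
Let $s_0,\vartheta_0>0$. Let $K=(K_j)$ be a sequence of compact sets $K_j\subset\overline B_r\times[t_j,1]$ that contains a point of order at least $s_0$. Then there are sequences $z=(\xi,\varepsilon)\in K$ and $\vv\in\R^n$ with
\[
s:=\ord\varepsilon\in[s_0,1],\qquad\ord\xi\ge s_0,\qquad\ord(\vv-\mathbf w(\xi))>s,
\]
such that, with $\kappa:=t^{s+\vartheta_0}/\varepsilon$, every $z'=(\zeta,\delta)\in K$ satisfies
\begin{equation}\label{eq:selected}
2\vv\cdot(\zeta-\xi)+(s+\kappa)\bigl(|\zeta-\xi|^2+\delta^2-\varepsilon^2\bigr)\ge\kappa|z'-z|^2 .
\end{equation}
\end{lemma}
\begin{proof}
A \emph{trial} is a triple $\St=(z,\vv,s)$, with $z\in K$ and $s\ge s_0$ real, such that
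\[
\ord\xi\ge s_0,\qquad\ord\varepsilon\ge s,\qquad\ord(\vv-\mathbf w(\xi))>s .
\]
Necessarily $s\le1$. Associate with it the polynomial
\[
\Psi_\St(\zeta,\delta):=\vv\cdot(\zeta-\xi)+\frac s2\bigl(|\zeta-\xi|^2+\delta^2-\varepsilon^2\bigr)+t^{s+\vartheta_0}(\delta-\varepsilon).
\]
A \emph{stage} is a trial with $\Psi_\St\ge0$ on $K$. This inequality is a rearrangement of \eqref{eq:selected}, so we need a stage with $\ord\varepsilon=s$. Suppose that there is none.

Stages exist. A minimizer $z$ of $\frac{s_0}2|z'|^2+t^{s_0+\vartheta_0}\delta$ on $K$ has order at least $s_0$, and $(z,s_0\xi,s_0)$ is a stage by \eqref{eq:velocity}. Likewise, \eqref{eq:velocity} gives the following rule.
\begin{itemize}
\item[(A)] Let $\St_1=(z_1,\vv_1,s_1)$ be a trial, and let $z_2$ minimize $\Psi_{\St_1}$ on $K$. If $\ord(z_2-z_1)\ge s_1$, then $(z_2,\vv_1+s_1(\xi_2-\xi_1),s_1)$ is a stage.
\end{itemize}
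Define
\begin{align*}
C(\St)&:=\{y\in K:\ \ord(y-z)>s,\ \ord\Psi_\St(y)>2s\},\\
I(\St)&:=\{y\in K:\ \Psi_\St(y)\le t^{2s}\}\supset C(\St).
\end{align*}
Let $\St$ be a stage and $\St_1$ a trial with $s_1>s$ and $z_1\in C(\St)$. Then
\begin{equation}\label{eq:compare}
\Psi_{\St_1}(y)=\Psi_\St(y)-\Psi_\St(z_1)+\mathbf e\cdot(y-z_1)+\frac{s_1-s}2|y-z_1|^2,
\end{equation}
where
\[
\mathbf e:=\bigl(\vv_1-\vv-s(\xi_1-\xi),\ \ (s_1-s)\varepsilon_1+t^{s_1+\vartheta_0}-t^{s+\vartheta_0}\bigr).
\]
By \eqref{eq:velocity}, $\ord\mathbf e>s$. Let $y\in I(\St_1)$. Since $\Psi_\St(y)\ge0$, \eqref{eq:compare} gives first $\ord(y-z_1)>s$ and then $\ord\Psi_\St(y)>2s$. We have proved:
\begin{itemize}
\item[(B)] If $\St$ is a stage and $\St_1$ is a trial with $s_1>s$ and $z_1\in C(\St)$, then $I(\St_1)\subset C(\St)$.
\end{itemize}
For stages, write $\St\prec\St_1$ if $s<s_1$ and $z_1\in C(\St)$. By (B), this relation is transitive.

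\emph{No stage is maximal.} Given $\St$, take $\St_1:=(z,\mathbf w(\xi),s_1)$. If $s_1>s$ is close enough to $s$, this is a trial and $\ord\mathbf e\ge s_1$. By \eqref{eq:compare}, a minimizer $y$ of $\Psi_{\St_1}$ has $|y-z|\le2|\mathbf e|/(s_1-s)$. Now (A) gives a stage, which lies above $\St$ by (B).

\emph{Every chain has an upper bound.} Since $s$ increases strictly along chains, it suffices to consider a sequence $\St_1\prec\St_2\prec\cdots$. By (B), $I(\St_{i+1})\subset C(\St_i)\subset I(\St_i)$. Each $I(\St_i)$ is defined by a sequence of nonempty subsets of the $K_j$. A diagonal argument therefore gives a point $z$ in every $I(\St_i)$, hence in every $C(\St_i)$. With $s:=\sup s_i$, the triple $\St:=(z,\mathbf w(\xi),s)$ is a trial. By (B), a minimizer $y$ of $\Psi_\St$ lies in every $C(\St_i)$, so $\ord(y-z)\ge s$. Now (A) gives a stage above all $\St_i$.

These two statements contradict Zorn's lemma.
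\end{proof}

\subsection{Exclusion of polynomial blow-up}

\begin{proposition}[No polynomial blow-up]\label{prop:core}
Suppose that $(M,g)$ is not conformal to the round sphere. Let $p\in M$ and $r,s_0>0$. There are no solutions $u_j$ and numbers $t_j\to0$ with both of the following properties:
\begin{itemize}
\item every center $(\zeta,\delta)$ of $u_j$ with $d(\zeta,p)\le r$ has $\delta\ge t_j$;
\item some center of $u_j$ has $d(\zeta,p)+\delta\le t_j^{s_0}$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose that they exist; we may take $r$ small. Apply Lemma~\ref{lem:selection} to the sets of centers over $\overline B_r(p)$, with $\vartheta_0:=s_0/4$. Consider the tangent vector
\[
\dot z:=\bigl(g(\xi)^{-1}\vv,\ (s+\kappa)\varepsilon\bigr)
\]
at the selected center $z$. Then $\ord\kappa=s_0/4$, $\ord\dot z\ge s_0$, and $\ord(\dot z-\partial z)>s$.

\medskip\noindent\textbf{The functional increases in the direction $\dot z$.}
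By \eqref{eq:size}, $4s\le\ord E\le(n-2)s$ and $dE(\dot z-\partial z)=o(E)$. Let $\widetilde E$ be obtained from $E^\flat$ by replacing its coefficients by their Taylor polynomials at $p$ of degree $\lceil n/s_0\rceil$. By Proposition~\ref{prop:expansion},
\[
\ord(E-\widetilde E)\ge(n-1)s,\qquad\ord\nabla(E-\widetilde E)\ge(n-2)s .
\]
Since $\ord\partial z>0$, we get $dE(\dot z)=d\widetilde E(\partial z)+o(E)$. Now $\widetilde E$ is a real polynomial in $\xi,\varepsilon,\log\varepsilon$. The Leibniz rule gives, in $\mathbb F$,
\[
\partial\bigl(\widetilde E(z)\bigr)=d\widetilde E(\partial z)+\widetilde E_*(\xi)\varepsilon^{n-2}\bigl(\partial(\log\varepsilon)-\partial\varepsilon/\varepsilon\bigr).
\]
As $\ord\log\varepsilon=0$, the last factor tends to $-s$ by \eqref{eq:derivation}. The last term is therefore $o(E)$, by Proposition~\ref{prop:size}. Applying \eqref{eq:derivation} to $\widetilde E(z)$, we conclude that
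\begin{equation}\label{eq:increase}
dE(\dot z)=(\ord E+o(1))\,E>0 .
\end{equation}

\medskip\noindent\textbf{The center $z$ is extremal.}
Let $z'$ be a center with $\zeta\in M_\xi$ and $|k_z(z')|\ge\frac12$. Then
\[
\dot z\cdot k_z(z')=\frac\varepsilon Q\Bigl[2\vv\cdot\hat\zeta+(s+\kappa)\bigl(|\hat\zeta|_g^2+\delta^2-\varepsilon^2\bigr)\Bigr].
\]
If $|\hat\zeta|\ge t^{s_0/2}$, the bracket is at least $sQ/2$. Otherwise $z'\in K$, and the bracket differs from the left side of \eqref{eq:selected} by $O(t^{s_0/2}Q)=o(\kappa Q)$. Also $|z'-z|^2\ge Q/C$, because $|k_z(z')|\ge\frac12$. In both cases the bracket is at least $\kappa Q/C$. Since $t\le\varepsilon$, the unit vector $a:=\dot z/|\dot z|$ satisfies
\[
a\cdot k_z(z')\ge\frac{\varepsilon\kappa}{C|\dot z|}\ge2\varepsilon t^{-s_0/2}\ge2\varepsilon^{1-s_0/2}.
\]
The same bound holds for $a\cdot e=(s+\kappa)\varepsilon/|\dot z|$.

These bounds, \eqref{eq:increase}, and $\varepsilon\le t^{s_0/2}$ hold simultaneously for infinitely many indices. This contradicts Proposition~\ref{prop:force} with $\vartheta=s_0/2$.
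\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Otherwise there are solutions $u_j$ and points $p_j$ with $d(p_j,p)<r\mathsf M_j^{-\alpha}$ and $u_j(p_j)\ge j\mathsf M_j^\alpha$. Then $\mathsf M_j\to\infty$. By \eqref{eq:center-height}, for large $j$ all centers over $\overline B_{r/2}(p)$ have scale at least $t_j:=\mathsf M_j^{-2/m}$. Lemma~\ref{lem:centers} gives a center with $d(\xi,p)+\varepsilon\le C\mathsf M_j^{-\alpha/(2m)}$. This contradicts Proposition~\ref{prop:core}. The last assertion follows by taking $\alpha<\min\{1,1/N\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite-type}]
Let \eqref{eq:finite-type} hold on $\overline B_r(p)$. In particular, $g$ is not conformal to the round metric. Suppose that $u_j$ blows up at $p$. By Lemma~\ref{lem:centers}, we may assume that $u_j$ has centers tending to $(p,0)$. Among the centers over $B_r(p)$, choose $z$ to minimize
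\[
\varepsilon/(r-d(\xi,p)).
\]
The minimum tends to zero. Hence every center with $d(\zeta,\xi)\le3\varepsilon$ has $\delta\ge(1-o(1))\varepsilon$. Also, every center over $\overline B_{r/2}(p)$ has $\delta\ge\varepsilon/2$.

It follows that $e\cdot k_z(z')\ge C^{-1}$ for all centers with $\zeta\in M_\xi$ and $|k_z(z')|\ge\frac12$. Proposition~\ref{prop:force}, with $a=e$, gives $\partial_\varepsilon E(z)\le0$ along a subsequence. We may assume that $\xi$ converges. Near its limit, Propositions~\ref{prop:expansion} and \ref{prop:size} give
\[
E=E_4\varepsilon^4+E_6\varepsilon^6+O(\varepsilon^7),\qquad E_4\ge0,
\]
and this expansion can be differentiated. Thus $4E_4(\xi)+6E_6(\xi)\varepsilon^2\le C\varepsilon^3$. This implies $E_4(\xi)\le C\varepsilon^2$ and $E_6(\xi)\le C\varepsilon$. Now apply \eqref{eq:size} at the scale $\varepsilon^{1/2}$:
\[
\WW_g(\xi)^2\le C\varepsilon^{-3}E(\xi,\varepsilon^{1/2})\le C\varepsilon^{1/2}.
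\]
By \eqref{eq:finite-type}, $d(\xi,p)\le C\varepsilon^{1/(4N)}$. This contradicts Proposition~\ref{prop:core}, applied on $\overline B_{r/2}(p)$ with $t=\varepsilon/2$ and $s_0=1/(5N)$.

If $g$ is of finite type everywhere, the solutions are thus uniformly bounded. The maximum of a solution has a positive lower bound, because $-L_g$ is coercive. Harnack's inequality and elliptic estimates give compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codimension}]
\textbf{Jets of maps.}
Let $J^r$ be the space of $r$-jets at $0$ of maps $f:\R^n\to\R^n$, and let $\mathfrak m$ be the ideal of the origin in $\R[x]$. The set
\[
Z_r:=\bigl\{f\in J^r:\ \dim\R[x]/((f)+\mathfrak m^{r+1})>r\bigr\}
\]
is algebraic. Let $f\notin Z_r$. Two consecutive ideals $(f)+\mathfrak m^i$, $0\le i\le r+1$, must coincide, so $\mathfrak m^r\subset(f)+\mathfrak m^{r+1}$. Hence every smooth map with this jet satisfies $|f(x)|\ge c|x|^r$ near $0$. It also follows that no extension of the jet lies in $Z_{r'}$ for $r'>r$.

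Take $r':=(r+1)^n$. Every $f\in J^r$ has an extension outside $Z_{r'}$, namely $(f_i+x_i^{r+1})_i$. Indeed, the quotient is then spanned by the monomials with all exponents at most $r$. So $Z_{r'}$ lies in the preimage of $Z_r$ and contains none of its irreducible components. Therefore $\operatorname{codim}Z_r\to\infty$. Fix $r$ with $\operatorname{codim}Z_r>n+\dim\mathcal X$.

\medskip\noindent\textbf{Jets of metrics.}
In a chart, let $e_1,\dots,e_n$ be the Gram--Schmidt frame of $g$. The matrix $(W_g(e_1,e_a,e_1,e_b))_{2\le a,b\le n}$ is symmetric and trace-free. The space of such matrices has dimension at least $n$. Let $\mathsf F(g)$ be the image of this matrix under a fixed linear surjection onto $\R^n$.

Linearize the matrix in the direction of a trace-free tensor $A_{ab}(x)$, $2\le a,b\le n$, using linear coordinates adapted to the frame at a given point. At that point the coefficient of $\partial_1^2A$ is $-\frac{n-3}{2(n-2)}\operatorname{Id}$; see the proof of \cite[Proposition~5.3]{GLM}. By the formal Cauchy--Kovalevskaya theorem, the linearized operator is onto on formal power series. Thus $j^{r+2}_xg\mapsto j^r_x\mathsf F(g)$ is a submersion.

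\medskip\noindent\textbf{Perturbation.}
Cover $M$ by finitely many compact sets, each contained in a chart. Consider the families for which $j^r_x\mathsf F(g_y)\notin Z_r$ for all $y\in\mathcal X$ and all $x$ in each of these sets. They form an open set, and their members are of finite type everywhere.

To prove density, choose tensors $h_1,\dots,h_L$ whose $(r+2)$-jets span the full jet space at each point of $M$. For small $\mathbf t\in\R^L$, the map
\[
(\mathbf t,y,x)\longmapsto j^r_x\mathsf F\Bigl(g_y+\sum_it_ih_i\Bigr)
\]
is a submersion in $\mathbf t$. The preimage of $Z_r$ is therefore a finite union of submanifolds of dimension less than $L$. Its projection to $\R^L$ has measure zero, so almost every small $\mathbf t$ gives a family in the open set. Theorem~\ref{thm:finite-type} completes the proof.
\end{proof}

\appendix
\section{The spherical chart}\label{app:chart}
\begin{proof}[Proof of Lemma~\ref{lem:chart}]
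Use normal coordinates at $\xi$, and write $\Gamma_x:=\Gamma(\xi,x)$. By \eqref{eq:hadamard},
\begin{equation}\label{eq:Gamma}
\Gamma(x,y)=|x-y|^2\bigl(1+O(|x|^2+|y|^2)\bigr).
\end{equation}
Since $\Gamma\in C^4$, the second derivatives of $\Gamma-|x-y|^2$ are $O(|x|^2+|y|^2)$. Hence $\hat x=x+O(|x|^3)$ and $\partial\hat x=\operatorname{Id}+O(|x|^2)$. Away from $\xi$, the function $X$ is bounded. So $x\mapsto\hat x$ is a diffeomorphism on $M_\xi$, and
\begin{equation}\label{eq:X}
\Gamma_y^{-1}=|X(y)|^2+O(1),\qquad\varrho(y)/\Gamma_y=(1+\varepsilon^2|X(y)|^2)(1+O(\varepsilon^2))
\end{equation}
on $M$. This gives \eqref{eq:measure}. It also gives the estimate for $Y$, since
\[
Y=m\,\frac{(2\varepsilon X,\ 1-\varepsilon^2/\Gamma_y)}{1+\varepsilon^2/\Gamma_y},\qquad\Theta=\frac{(2\varepsilon X,\ 1-\varepsilon^2|X|^2)}{1+\varepsilon^2|X|^2}.
\]

We claim that, if $x$ is close to $\xi$ and $d(\xi,y)\ge|x|$, then
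\begin{equation}\label{eq:inversion}
\frac{\Gamma(x,y)}{\Gamma_x\Gamma_y}=|X(x)-X(y)|^2\bigl(1+O(|x|^2)\bigr).
\end{equation}
If $d(\xi,y)\le C_1|x|$, this follows from \eqref{eq:Gamma} and $|X(x)-X(y)|=|\hat x-\hat y|/(|\hat x||\hat y|)$. Otherwise, for $C_1$ large, $|X(y)|\le|X(x)|/2$. Taylor's formula in $x$ gives
\[
\Gamma(x,y)=\Gamma_y-2\Gamma_y\,x\cdot X(y)+|x|^2+O(|x|^2\Gamma_y).
\]
Divide by $\Gamma_x\Gamma_y$, and use \eqref{eq:X} and $x/\Gamma_x=X(x)+O(|x|)$. The result is $|X(x)-X(y)|^2+O(1)$, which proves \eqref{eq:inversion}.

Estimate \eqref{eq:kernel} follows from \eqref{eq:X}, \eqref{eq:inversion}, and symmetry. The same estimates give
\[
\frac{\delta^2+\Gamma(\zeta,y)}{\Gamma_y}=\delta^2|X(y)|^2+|\hat\zeta|^2|X(y)-X(\zeta)|^2\bigl(1+O(|\hat\zeta|^2)\bigr)+O(\delta^2).
\]
The main term equals $(\delta^2+|\hat y-\hat\zeta|^2)/|\hat y|^2$, which is at least $\delta^2/(\delta^2+|\hat\zeta|^2)$. The relative error is therefore $O(Q)$. Together with \eqref{eq:X}, this proves \eqref{eq:other-bubble}.
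\end{proof}

\section{Expansion of the reduced functional}\label{app:expansion}
\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
\textbf{A class of expansions.}
Using a smooth frame near $p$, write $x=\exp_\xi(\varepsilon y)$ for $|y|\le r_0/\varepsilon$, and set $\langle y\rangle:=2+|y|$. Call a family $\phi_z$ of functions on $M$ \emph{expandable} if it is bounded by a power of $\Lambda$ and, in these coordinates,
\[
\phi_z=\sum_{l=0}^{n-2}\varepsilon^l\phi_l(\xi,y)+\varepsilon^{n-2}\log\varepsilon\,\phi_*(\xi,y)+O\bigl((\varepsilon\langle y\rangle)^{n-1}\Lambda^C\bigr).
\]
Here $\phi_l$ and each of its $\xi$-derivatives are required to be $O(\langle y\rangle^l\log^C\langle y\rangle)$, and $\phi_*$ obeys the same bounds as $\phi_{n-2}$. Since $\varepsilon\langle y\rangle\le C$, sums and products of expandable families are expandable. So are real powers of families that have $\phi_0=1$ and lie between positive constants.

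Identify $y$-space with $S^n$ by stereographic projection. By \eqref{eq:hadamard} and Taylor's theorem, $Y$, $\varepsilon\partial_iY$, and $d\nu_z/d\sigma$ have expansions of this form. Write $d(x,x')^2$ as a quadratic form in $x-x'$ with smooth coefficients. We then see that the ratio of the kernels of $\TT_z$ and $\TT_0$ has such an expansion too, with leading term $1$ and with $\langle y\rangle+\langle y'\rangle$ in place of $\langle y\rangle$.

For real $0\le l<n$, the function $\langle y\rangle^l$ belongs to $L^1(\sigma)$, and
\begin{equation}\label{eq:gain}
\TT_0\langle y\rangle^l\le C\langle y\rangle^{\max\{l-1,0\}}.
\end{equation}
The complement of the coordinate ball contributes $O(\varepsilon^n\langle y\rangle^{n-2}\Lambda^C)$ to $\TT_z\phi_z$. Extending the integral of each coefficient to all $y'$ produces an admissible remainder, since $\varepsilon\langle y'\rangle\ge r_0$ on the added region. Hence $\TT_z$ preserves expandability. Likewise, $\int\phi_z\,d\nu_z$ has an expansion with smooth coefficients in $\xi$ and remainder $O(\varepsilon^{n-1}\Lambda^C)$.

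\medskip\noindent\textbf{The formal solution.}
Insert expansions of $f_z$ and $\cc_z$, with leading terms $1$ and $0$, into \eqref{eq:projected}. Each order, including the logarithmic one, gives a system
\[
f_l=\TT_0(qf_l+m\,\cc_l\cdot\theta)+h_l,\qquad\int f_l\,\theta\,d\sigma=\mathbf d_l .
\]
Its data are determined by lower orders, and $h_l$ has the growth allowed at order $l$. The system is uniquely solvable in $L^1(\sigma)$. A sufficiently high power of $\TT_0$ maps $L^1$ to $L^\infty$. Iterating the equation and using \eqref{eq:gain}, we see that $f_l$ and its $\xi$-derivatives have the allowed growth.

Let $\bar\cc$ be the resulting finite sum for $\cc_z$. Let $\bar f$ be the finite sum for $f_z$ where $\varepsilon\langle y\rangle\le\Lambda^{-C_1}$, and let $\bar f:=1$ elsewhere. For large $C_1$, the family $\bar f$ is expandable and $\|\bar f-1\|_\infty\to0$. The pair $(\bar f,\bar\cc)$ solves the equations in \eqref{eq:projected} up to errors $O(\varepsilon^{n-1}\Lambda^C)$ in $L^1(\nu_z)$. Also
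\[
|f_z^q-\bar f^q-q(f_z-\bar f)|\le o(1)|f_z-\bar f| .
\]
Lemma~\ref{lem:linear} therefore gives $\|f_z-\bar f\|_1+|\cc_z-\bar\cc|\le C\varepsilon^{n-1}\Lambda^C$. This proves the expansion of $E$.

By \eqref{eq:gradient}, $\varepsilon\nabla(E-E^\flat)$ also has an expansion. The mean of each of its components over a segment of length $\varepsilon$ in the corresponding direction is $O(\varepsilon^{n-1}\Lambda^C)$. So its coefficients vanish one after another, which proves the gradient estimate.

Below order $n-2$, the formal system is invariant under $(y,\varepsilon)\mapsto(-y,-\varepsilon)$, combined with a change of sign of the first $n$ components of $Y$ and $\cc$. Hence $E_l=0$ for odd $l<n-2$.

\medskip\noindent\textbf{Comparison of two metrics.}
The function $A$ solves $L_gA=0$ in each variable near $(p,p)$, so it is smooth there. By \eqref{eq:hadamard}, the two formal systems differ only at the nonlogarithmic order $\varepsilon^{n-2}$. Let $\dot v(y)$ be the difference of the coefficients of $\varepsilon^{n-2}$ in $\varepsilon^mU_zf_z$. Write $U:=U^0_{(0,1)}$ and $\gamma:=n/|S^{n-1}|$. The equation
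\[
U_zf_z=\gamma\int G\,U_z^q(f_z^q+\cc_z\cdot Y)\,dV_g
\]
gives
\[
\dot v=\gamma\,|y|^{2-n}*\bigl(qU^{q-1}\dot v+mU^q\,\dot\cc\cdot\theta\bigr)+\gamma A(\xi,\xi)\int U^q .
\]
Multiply by $U^q$ and integrate. Since $\gamma|y|^{2-n}*U^q=U$, we obtain
\[
(1-q)\int U^q\dot v=\gamma A(\xi,\xi)\Bigl(\int U^q\Bigr)^2 .
\]
The coefficient of $\varepsilon^{n-2}$ in $E-E'$ is $-(q+1)\mathsf v^{-1}\int U^q\dot v$. This proves \eqref{eq:two-metrics}.
\end{proof}

\end{document}
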